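# Royden's theorem for Riemann surfaces of infinite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isometry between infinite-dimensional Teichmüller spaces is induced by a quasiconformal homeomorphism, possibly orientation-reversing. No holomorphy or smoothness is assumed, and the isometry need only be defined on a connected open set. The main tool is a Myers–Steenrod theorem for Finsler manifolds modelled on arbitrary Banach spaces. The same tool determines the isometries of Thompson's metric on every complete order unit space.

## 1. Introduction

Let $X$ be a hyperbolic Riemann surface. Its Teichmüller space $T(X)$ consists of the quasiconformal maps $f:X\to Z$, modulo conformal maps of the target and homotopy relative to the ideal boundary. It carries the Teichmüller metric $d=\frac12\inf\log K$, where $K$ is the maximal dilatation.

A quasiconformal homeomorphism $h:X\to Y$ induces the isometry $h_*[f]=[f\circ h^{-1}]$ from $T(X)$ onto $T(Y)$. We allow $h$ to reverse orientation, in which case $Z$ is replaced by its mirror image. The isometries $h_*$ are called *geometric*.

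**Previous results.** Royden [Ro] proved for closed surfaces that every isometry, and even every local isometry, is geometric. Earle and Kra [EK] treated surfaces of finite type, where there are a few low-dimensional exceptions.

In infinite dimensions the known theorems concern *globally defined biholomorphic* maps. These were shown to be geometric by Earle and Gardiner [EG] for finitely generated fundamental groups, by Lakic [La] for finite genus, and by Markovic [Ma] in general. To my knowledge, the problem for arbitrary isometries has remained open, even for the universal Teichmüller space. Holomorphy cannot be read off from discs: isometrically embedded hyperbolic discs are holomorphic or antiholomorphic in finite dimensions, but not in infinite dimensions [An].

We settle both the global and the local problem.

**Theorem A.** *Let $X,Y$ be hyperbolic Riemann surfaces with $\dim T(X)=\infty$. Let $F$ be a distance-preserving map from a nonempty connected open set $U\subset T(X)$ onto an open subset of $T(Y)$. Then $F=h_*|_U$ for a quasiconformal homeomorphism $h:X\to Y$, which may reverse orientation.*

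In particular, every surjective isometry of the universal Teichmüller space is induced by a quasisymmetric homeomorphism of the circle, of either orientation. Also, any ball in $T(X)$ determines the Riemann surface at its centre up to mirror image. By contrast, all infinite-dimensional Teichmüller spaces are locally bi-Lipschitz equivalent [Fl].

**Method.** Huang, Kudaybergenov and Yan [HKY] classify the linear isometries of a non-homogeneous metric on an operator algebra by magnifying the metric. The limit $\lim_{\lambda\downarrow0}d(0,\lambda x)/\lambda$ recovers the operator norm, and Kadison's theorem then applies. We follow this plan, with Markovic's theorem on linear isometries in place of Kadison's. Our maps are nonlinear, so we must first prove that their magnifications converge.

A *Finsler manifold* here is a connected $C^1$ Banach manifold with a norm $\|\cdot\|_x$ on each tangent space, such that the associated length metric $d$ induces the manifold topology. We call it *Dini* if each point has a chart, with values in a Banach space $(E,|\cdot|)$, in which the norms $\|\cdot\|_x$ are equivalent to $|\cdot|$ and
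$$\|v\|_x\le e^{\omega(|x-y|)}\|v\|_y .\tag{1}$$
Here $\omega$ is positive and nondecreasing on $(0,\infty)$, and $\int_0^1\omega(r)\,dr/r<\infty$. No smoothness or strict convexity of the norms is required.

**Theorem B.** *A distance-preserving bijection $f$ between open subsets of Dini Finsler manifolds is a $C^1$ diffeomorphism, and each $Df(p)$ is a surjective real-linear isometry. If $\omega(r)=O(r^\alpha)$ on both sides, with $0<\alpha\le1$, then $f$ is locally $C^{1,\alpha}$ in the given charts.*

This extends the Myers–Steenrod theorem. It was known for finite-dimensional Finsler manifolds, in the smooth case [DH] and the Hölder case [MT], and for Riemannian Hilbert manifolds [GJR]. The lack of a version for general Banach–Finsler manifolds is noted in [JJS, Remark 2.6]. Continuity of the norms alone does not suffice, even in finite dimensions [CH].

Section 5 gives a second application, to Thompson's metric (Theorem C).

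## 2. Proof of Theorem B

We begin with a quantitative local Mazur–Ulam lemma. Its proof adapts the reflection argument of Vogt and Väisälä [Vä]. Related estimates appear in [Ge].

**Lemma 1.** *Let $f:\Omega\to\Omega'$ be a bijection between subsets of real normed spaces. Suppose $f$ and $f^{-1}$ are $e^\varepsilon$-Lipschitz, where $0<\varepsilon\le\frac12$. Let $a,b\in\Omega$ and $r=\|a-b\|$. Suppose the closed balls of radius $2r$ about $a$ and $f(a)$ lie in $\Omega$ and $\Omega'$ respectively. Then*
$$\big\|f(a)+f(b)-2f\big(\tfrac{a+b}2\big)\big\|\le25\,\varepsilon r .$$

*Proof.* Put $m=(a+b)/2$ and
$$s(x)=a+b-x,\qquad s'(y)=f(a)+f(b)-y,\qquad t=f^{-1}s'f .$$
On its natural domain, $t$ is an $e^{2\varepsilon}$-bi-Lipschitz involution. Both $s$ and $t$ interchange $a$ and $b$.

Let $\rho(x)=\max(\|x-a\|,\|x-b\|)$, so that $\rho(sx)=\rho(x)$. If $e^{2\varepsilon}\rho(x)\le2r$, then $x\in\Omega$ and
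$$\|s'f(x)-f(a)\|=\|f(b)-f(x)\|\le2r .$$
In that case $tx$ is defined and $\rho(tx)\le e^{2\varepsilon}\rho(x)$.

Let $n\ge0$ be the largest integer with $2^{n+1}\varepsilon\le1$. By induction, every word $w$ in $s,t$ with at most $2^n$ letters $t$ is defined at $m$ and satisfies
$$\|wm-m\|\le\rho(wm)\le er/2<2r .$$

Define $t_0=t$ and $t_{j+1}=t_jst_j$, and put $\delta_j=\|t_jm-m\|$. The word $t_j$ has $2^j$ letters $t$. On its domain it is an involution with bi-Lipschitz constant $\exp(2^{j+1}\varepsilon)$. Hence, for $j<n$,
$$\delta_{j+1}=\|t_j(st_jm)-t_j(t_jm)\|\ge e^{-2^{j+1}\varepsilon}\|st_jm-t_jm\|=2e^{-2^{j+1}\varepsilon}\delta_j .$$
Thus $er/2\ge\delta_n\ge2^ne^{-1}\delta_0$. Since $2^{n+2}\varepsilon>1$, we get $\delta_0\le2e^2\varepsilon r$. Finally,
$$\|f(a)+f(b)-2f(m)\|=\|f(tm)-f(m)\|\le e^{\varepsilon}\delta_0\le2e^{5/2}\varepsilon r\le25\,\varepsilon r.\qquad\square$$

Now let $f$ be as in Theorem B and fix a point $p_0$. Choose convex charts at $p_0$ and $f(p_0)$ satisfying (1) with a common $\omega$. After rescaling the argument of $\omega$, we may take the reference norms $|\cdot|$ to be the Finsler norms at these two points. Shrink the charts so that
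$$\tfrac12|v|\le\|v\|_x\le2|v| .$$
All points below are sufficiently close to $p_0$ or $f(p_0)$, and all radii are sufficiently small.

**Step 1: magnifying the metric.** We claim that if $|x-p|\le r$ and $|y-p|\le r$, then
$$e^{-\omega(11r)}\|x-y\|_p\le d(x,y)\le e^{\omega(11r)}\|x-y\|_p .\tag{2}$$
The straight segment gives the upper bound, and its length is at most $4r$. A path from $x$ to $y$ of length less than $5r$ stays in the chart, since the chart contains a $d$-ball about its centre. It therefore stays within $|\cdot|$-distance $11r$ of $p$, and (1) gives the lower bound.

Applying (2) at $p_0$ and $f(p_0)$ shows that $f$ and $f^{-1}$ are $2$-Lipschitz for $|\cdot|$ near these points.

**Step 2: second differences.** Let $r=|a-b|>0$. Restrict $f$ to $\Omega=\{x:|x-a|\le16r\}$, and use the norms $\|\cdot\|_a$ and $\|\cdot\|_{f(a)}$.

The image $f(\Omega)$ contains the closed $|\cdot|$-ball of radius $8r$ about $f(a)$ and lies in the ball of radius $32r$. Since $\|a-b\|_a\le2r$, the ball hypotheses of Lemma 1 hold. By (2) we may take $\varepsilon=2\omega(352r)$. Therefore
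$$\big|f(a)+f(b)-2f\big(\tfrac{a+b}2\big)\big|\le\eta(|a-b|)\,|a-b|,\qquad \eta(r)=200\,\omega(352r).\tag{3}$$
By the Dini condition, $\sigma(r)=\sum_{n\ge0}\eta(2^{-n}r)$ is finite and tends to $0$ with $r$.

**Step 3: magnifying the map.** Put $\Delta_n(v)=2^n\big(f(p+2^{-n}v)-f(p)\big)$. By (3),
$$|\Delta_n(v)-\Delta_{n+1}(v)|\le\eta(2^{-n}|v|)\,|v| .$$
So $L_pv=\lim_n\Delta_n(v)$ exists for every $v$. For small $v$, uniformly in $p$,
$$|f(p+v)-f(p)-L_pv|\le\sigma(|v|)\,|v| .\tag{4}$$
Again by (3),
$$|\Delta_n(v)+\Delta_n(w)-\Delta_{n+1}(v+w)|\le\eta(2^{-n}|v-w|)\,|v-w| ,$$
so $L_p$ is additive. By (2), $\|L_pv\|_{f(p)}=\|v\|_p$. Hence $L_p$ is a real-linear isometry, and by (4) it is the Fréchet derivative of $f$ at $p$.

Let $|v|=|p-q|=r$. Applying (4) to the pairs $(p,q+v)$, $(p,q)$ and $(q,q+v)$ gives $|L_pv-L_qv|\le4r\sigma(2r)$. Thus, in operator norm,
$$|L_p-L_q|\le4\sigma(2|p-q|).$$
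So $f$ is $C^1$, and it is $C^{1,\alpha}$ if $\omega(r)=O(r^\alpha)$. The same holds for $f^{-1}$, so $L_p$ is surjective by the chain rule. $\square$

## 3. Isometries are holomorphic or antiholomorphic

### 3.1. Background

Let $Q(X)$ be the Banach space of holomorphic quadratic differentials with $\|\varphi\|=\int_X|\varphi|<\infty$. Write $[\mu]=\pi(\mu)$ for the point of $T(X)$ given by a Beltrami coefficient $\mu$, and $0$ for the base point. We use the following results. The first three are standard; see [GL].

**(T1)** The space $T(X)$ is a complex Banach manifold. The map $\pi$ is holomorphic and has a local holomorphic section through each $\mu$. Geometric isometries are holomorphic or antiholomorphic according to orientation, and they allow any point to be taken as base point. The pairing $\int\nu\varphi$ identifies the tangent space at $0$ with $Q(X)^*$. The metric $d$ induces the manifold topology and is the length metric of these dual norms [OB]. Explicitly,
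$$\|v\|_{\pi(\mu)}=\inf\big\{\|\nu/(1-|\mu|^2)\|_\infty:\ D\pi(\mu)\nu=v\big\}.$$

**(T2)** Each $q\ne0$ has a representative $\mu$ with $\|\mu\|_\infty=k:=\tanh d(0,q)$. For $0\le s\le k$,
$$d([s\mu/k],q)=d(0,q)-\operatorname{artanh}s .$$

**(T3)** (Reich–Strebel.) If $\psi\in Q(X)$ has norm one, then
$$e^{-2d(0,[\mu])}\le\int_X\frac{\big|1+\mu\psi/|\psi|\big|^2}{1-|\mu|^2}\,|\psi| .$$

**(T4)** (Markovic [Ma, Theorem 1.1].) If $Q(X)$ is infinite-dimensional, every surjective *complex-linear* isometry $Q(Y)\to Q(X)$ equals $\theta\alpha^*$, where $|\theta|=1$ and $\alpha:X\to Y$ is a conformal bijection.

The norms in (T1) satisfy (1) with $\omega(r)=Cr$ in small holomorphic charts. This goes back to Earle and Eells [EE], and the verification is short. Let $s$ be a local section and suppose $D\pi(s(y))\nu=v$. Then
$$\nu'=\nu+Ds(x)\big(v-D\pi(s(x))\nu\big)$$
satisfies $D\pi(s(x))\nu'=v$ and $\|\nu'-\nu\|_\infty\le C|x-y|\,\|\nu\|_\infty$. The weight $(1-|s(x)|^2)^{-1}$ is also locally Lipschitz in $x$, with values in $L^\infty$. This gives (1), so Theorem B applies to $T(X)$.

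### 3.2. Real-linear isometries

Theorem B gives real-linear isometries of the spaces $Q(X)^*$. To use (T4), we must pass to the preduals and recover the complex structure. The first step is a standard uniqueness-of-preduals argument; compare [Go] and [EG].

**Lemma 2.** *For every surjective real-linear isometry $L:Q(X)^*\to Q(Y)^*$ there is a surjective real-linear isometry $S:Q(Y)\to Q(X)$ with*
$$\operatorname{Re}\langle Lv,\psi\rangle=\operatorname{Re}\langle v,S\psi\rangle .$$

*Proof.* Regard all spaces as real. The space $Q(X)$ is separable. By the theorems of Montel and Fatou, its closed unit ball is compact for locally uniform convergence. By the Dixmier–Ng theorem [Ng], $Q(X)$ is a dual space. Being a separable dual, it has the Radon–Nikodým property.

We use two classical theorems [FH]. By Phelps's theorem, the unit ball of such a space is the closed convex hull of its strongly exposed points. By Šmulyan's criterion, these points, viewed in $Q(X)^{**}$, are exactly the Fréchet derivatives of the norm of $Q(X)^*$ at its points of differentiability.

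Thus $Q(X)$ is the closed span of these derivatives, and likewise for $Y$. The adjoint $L^*$ maps one set of derivatives onto the other. So it restricts to the required map $S$. $\square$

We call $S$ the *preadjoint* of $L$. The next proof uses a real form of equimeasurability, a technique that Markovic [Ma] introduced into this subject.

**Lemma 3.** *If $\dim_{\mathbb C}Q(X)\ge3$, every real-linear isometric embedding $S:Q(X)\to Q(Y)$ is complex-linear or conjugate-linear.*

*Proof.* Write $S=A+B$, where
$$A\varphi=\tfrac12\big(S\varphi-iS(i\varphi)\big),\qquad B\varphi=\tfrac12\big(S\varphi+iS(i\varphi)\big).$$
Then $A$ is complex-linear and $B$ is conjugate-linear. Suppose both are nonzero. Choose a complex three-dimensional subspace $E\subset Q(X)$ on which both are nonzero.

Fix nonzero $\varphi_0\in Q(X)$ and $\psi_0\in Q(Y)$. Let $X_0,Y_0$ be the complements of their zero sets. For $x\in X_0$ and $y\in Y_0$, define complex-linear functionals on $E$ by
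$$e_x(\varphi)=\frac{\varphi}{\varphi_0}(x),\qquad a_y(\varphi)=\frac{A\varphi}{\psi_0}(y),\qquad b_y(\varphi)=\overline{\frac{B\varphi}{\psi_0}(y)} .$$
Put $\ell_{x,\tau}=e^{i\tau}e_x$ and $\ell'_{y,\tau}=e^{i\tau}a_y+e^{-i\tau}b_y$. Since $\int_0^{2\pi}|\operatorname{Re}(e^{i\tau}z)|\,d\tau=4|z|$, the identity $\|\varphi\|=\|S\varphi\|$ reads
$$\int_{X_0}\int_0^{2\pi}|\operatorname{Re}\ell_{x,\tau}(\varphi)|\,d\tau\,|\varphi_0|=\int_{Y_0}\int_0^{2\pi}|\operatorname{Re}\ell'_{y,\tau}(\varphi)|\,d\tau\,|\psi_0| .\tag{5}$$

Give $E^*\cong\mathbb R^6$ a Euclidean norm. Push the measure $|\ell|\,d\tau\,|\varphi_0|$ to the unit sphere by $\ell/|\ell|$, and do the same with $|\ell'|\,d\tau\,|\psi_0|$. The resulting measures are finite. They are even, as one sees by replacing $\tau$ with $\tau+\pi$. By (5) they have the same cosine transform. An even finite measure on a sphere is determined by its cosine transform [Sc, §3.5], so the two measures coincide.

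It follows that, for almost every $(y,\tau)$, the functional $\ell'_{y,\tau}$ lies in the $\sigma$-compact cone $\bigcup_x\mathbb Ce_x$. Fix a $y$ for which this holds for almost every $\tau$, and suppose $a_y,b_y$ are linearly independent. The functionals $\ell'_{y,\tau}$, $0\le\tau<\pi$, are then pairwise non-proportional. So $e_x\in\operatorname{span}(a_y,b_y)$ for uncountably many $x$. A nonzero $\varphi\in E$ annihilated by $a_y$ and $b_y$ then has uncountably many zeros, which is impossible.

Hence $a_y\wedge b_y=0$ for almost every $y$, and by continuity for every $y$. The function $a_y\wedge b_{y'}$ is holomorphic in $y$ and antiholomorphic in $y'$, and it vanishes on the diagonal. It therefore vanishes on all of the connected manifold $Y_0\times Y_0$.

Neither $a$ nor $b$ is identically zero, so all the $a_y$ and $b_y$ lie in one complex line. They have a nonzero common kernel, on which $S$ vanishes. This contradicts injectivity. $\square$

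**Proposition 4.** *The map $F$ in Theorem A is holomorphic or antiholomorphic.*

*Proof.* By Theorem B, $F$ is $C^1$ and its derivatives are surjective isometries. In particular $\dim T(Y)=\infty$. By Lemmas 2 and 3, the preadjoint of each $DF(p)$ is complex-linear or conjugate-linear, and hence so is $DF(p)$. These two conditions on $p$ are closed and mutually exclusive. Since $U$ is connected, one of them holds everywhere. $\square$

For $U=T(X)$ and $F$ surjective, Theorem A now follows from Markovic's classification of biholomorphic maps. The next section proves the full local statement, using only the linear result (T4).

## 4. Proof of Theorem A

It remains to deal with the constant $\theta$ in (T4). Earle and Gardiner [EG] did this for global automorphisms by studying Teichmüller discs. We use the same discs, in an argument confined to a small ball. The first lemma recognises them metrically.

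**Lemma 5.** *Let $\varphi\in Q(X)$ have norm one, let $q\ne0$, and put $k=\tanh d(0,q)$. Then $q=[k\bar\varphi/|\varphi|]$ if and only if every $C^1$ curve $c$ with $c(0)=0$ satisfies*
$$d(c(s),q)\ge d(0,q)-s\operatorname{Re}\langle c'(0),\varphi\rangle-o(s)\qquad(s\downarrow0).\tag{6}$$

*Proof.* Suppose (6) holds. Apply it to the curve in (T2). This gives $\operatorname{Re}\int\mu\varphi\ge k=\|\mu\|_\infty$, which forces $\mu=k\bar\varphi/|\varphi|$.

Conversely, let $q=[k\bar\varphi/|\varphi|]$ and $K=e^{2d(0,q)}$. In natural coordinates $z=x+iy$, in which $\varphi=dz^2$, the surface at $q$ has coordinates
$$w=u+iv=K^{1/2}x+iK^{-1/2}y .$$
The differential $\psi=dw^2$ has norm one.

Let $g$ be a quasiconformal map on $X$ with Beltrami coefficient $\nu$. Apply (T3) with base point $q$ to $\psi$ and to $g$, regarded as a function of $w$. The integrand is $|\partial_ug|^2/J_g=K^{-1}|\partial_xg|^2/J_g$, where the Jacobian $J_g$ is the same in both coordinates. Hence
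$$e^{-2d(q,[\nu])}\le\frac1K\int_X\frac{\big|1+\nu\varphi/|\varphi|\big|^2}{1-|\nu|^2}|\varphi|=\frac1K\Big(1+2\operatorname{Re}\int_X\nu\varphi+O(\|\nu\|_\infty^2)\Big).$$
Lift $c$ by a local section of $\pi$ through $0$ and take logarithms. This gives (6). $\square$

A *period* of a nonzero $\varphi\in Q(X)$ is a number $\pm\int_\gamma\sqrt\varphi$, where the path $\gamma$ joins zeros of $\varphi$ and otherwise avoids them. The periods form a countable set, because they are relative periods of the abelian differential $\sqrt\varphi$ on its double cover. Call $\varphi$ *spanning* if its periods span $\mathbb C$ over $\mathbb R$.

**Lemma 6.** *Let $\dim T(X)=\infty$. Let $G$ be a holomorphic isometry between open neighbourhoods of $0$ in $T(X)$, with $G(0)=0$ and $DG(0)=\theta I$. For every spanning $\varphi$ there is a conformal automorphism $g$ of $X$ with $g^*\varphi=\theta\varphi$.*

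*Proof.* Normalise $\|\varphi\|=1$ and put $p_t=[t\bar\varphi/|\varphi|]$ for small complex $t$. If (6) holds for a pair $(\psi,q)$ with $q$ in the domain of $G$, it holds for $(\bar\theta\psi,G(q))$. Lemma 5, applied to unimodular multiples of $\varphi$, therefore gives
$$G(p_t)=p_{\theta t}.\tag{7}$$

Let $M_tz=z+t\bar z$. The surface $X_t$ at $p_t$ is $X$ with the coordinates $M_tz$, where $z$ ranges over natural coordinates of $\varphi$. It carries the differential $\varphi_t=(dM_tz)^2$, of norm $1-|t|^2$.

The complex tangent line to the disc $\{p_t\}$ at $p_t$ is spanned by the unit vector $v_t\in Q(X_t)^*$ represented by $\bar\varphi_t/|\varphi_t|$. A meromorphic function of constant argument is constant, so
$$|\langle v_t,\psi\rangle|=\|\psi\|\iff\psi\in\mathbb C\varphi_t .$$
By (7), $DG(p_t)v_t$ is a unimodular multiple of $v_{\theta t}$. So the preadjoint of $DG(p_t)$ sends $\varphi_{\theta t}$ to a unimodular multiple of $\varphi_t$. By (T4) there are a conformal bijection $\alpha_t:X_t\to X_{\theta t}$ and a number $\lambda_t$ with
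$$\alpha_t^*\varphi_{\theta t}=\lambda_t^2\varphi_t,\qquad|\lambda_t|=1 .$$

As a homeomorphism of $X$, the map $\alpha_t$ preserves the zero set of $\varphi$. In natural coordinates it is affine, with linear part $\pm A_t$, where $A_t=M_{\theta t}^{-1}\lambda_tM_t$. Thus $A_t$ maps periods to periods. Since $\varphi$ is spanning, $A_t$ takes only countably many values.

For each value $A$, consider the closed set of $t$ for which
$$|M_{\theta t}Az|^2=|M_tz|^2\quad\text{for all }z\in\mathbb C.\tag{8}$$
These sets cover a disc, so by Baire's theorem one of them has interior. For that $A$, the identity (8) holds for all $t$, because it is polynomial in $t$ and $\bar t$.

Taking $t=0$ shows that the orientation-preserving map $A$ is a rotation $z\mapsto\lambda z$. Since
$$|M_tz|^2=(1+|t|^2)|z|^2+2\operatorname{Re}(t\bar z^2),$$
the linear terms of (8) give $\lambda^2=\theta$.

Choose $t$ with $A_t=A$ and put $g=\alpha_t$. This homeomorphism is conformal for the original structure of $X$ away from the zeros of $\varphi$, and hence everywhere. It satisfies $g^*\varphi=\theta\varphi$. $\square$

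**Lemma 7.** *Under the hypotheses of Lemma 6, some conformal automorphism $g$ of $X$ satisfies $g^*=\theta I$ on all of $Q(X)$.*

*Proof.* **Case 1: $\pi_1(X)$ is non-abelian.** Then $\operatorname{Aut}(X)$ is countable. We first show that the spanning differentials contain a nonempty open set.

Choose $\varphi_1\ne0$ and a natural coordinate $z$ for it, centred at a point where it does not vanish. Since $\dim Q(X)=\infty$, there is $\varphi_0\in Q(X)$ of the form $(z^n+O(z^{n+1}))\,dz^2$ for some $n\ge3$. In the coordinate $w=z/s$,
$$s^{-n-2}(s^n\varphi_1-\varphi_0)\longrightarrow(1-w^n)\,dw^2\qquad(s\downarrow0),$$
locally uniformly.

Let $\zeta=e^{2\pi i/n}$. The limit has simple zeros at $1,\zeta,\zeta^2$. Joining $1$ to the other two through the origin gives the periods $c(\zeta-1)$ and $c(\zeta^2-1)$, where $c=\int_0^1\sqrt{1-w^n}\,dw>0$. Their ratio $\zeta+1$ is not real.

Simple zeros, and these periods between them, vary continuously under locally uniform convergence. So for small $s$, the differential $s^n\varphi_1-\varphi_0$ has a neighbourhood in $Q(X)$ consisting of spanning differentials.

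By Lemma 6, this neighbourhood is covered by the countably many closed subspaces $\ker(g^*-\theta I)$. By Baire's theorem one of them has interior, and so equals $Q(X)$.

**Case 2: $\pi_1(X)$ is abelian.** We may take $X$ to be a disc, a punctured disc or a round annulus. It is then a bounded plane domain whose automorphisms are Möbius maps.

Fix distinct $a,b\in X$ and put $P(z)=(z-a)(z-b)^2(z-c)^3$. The ratio $\int_a^cP\,dz\big/\int_a^bP\,dz$ is a rational function of $c$. It equals $0$ at $c=a$ and $1$ at $c=b$. Being nonconstant, it is finite and non-real at some $c\in X\setminus\{a,b\}$.

For this $c$, the differential $P^2dz^2$ is spanning, and its three zeros have different orders. The automorphism $g$ from Lemma 6 must fix all three. Hence $g$ is the identity and $\theta=1$. $\square$

*Proof of Theorem A.* By Proposition 4, after replacing $Y$ by its mirror image if necessary, we may assume that $F$ is holomorphic. After changing base points, we may assume that $0\in U$ and $F(0)=0$.

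By Lemma 2 and (T4), the preadjoint of $DF(0)$ is $\theta\alpha^*$ for a conformal bijection $\alpha:X\to Y$. The derivative of $\alpha_*$ at $0$ has preadjoint $\alpha^*$. So $G=\alpha_*^{-1}\circ F$ satisfies the hypotheses of Lemma 6.

Take $g$ from Lemma 7. Then $H=g_*^{-1}\circ G$ is a holomorphic isometry with $H(0)=0$ and $DH(0)=I$. It maps a small metric ball about $0$ into itself, and in a chart this ball is a bounded domain.

Cartan's uniqueness theorem holds in Banach spaces [FV]: a holomorphic self-map of a bounded domain that fixes a point with derivative $I$ is the identity. So $H$ is the identity near $0$, and hence on $U$ by the identity theorem. Thus $F=(\alpha\circ g)_*$ on $U$. $\square$

## 5. Isometries of Thompson's metric

Let $V$ be a complete order unit space and $C$ the interior of its positive cone. *Thompson's metric* on $C$ is
$$d(x,y)=\log\inf\{\lambda\ge1:\lambda^{-1}x\le y\le\lambda x\}.$$
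Its surjective isometries were determined by Walsh [Wa] in finite dimensions, by Hatori and Molnár [HM] for $C^*$-algebras, and by Lemmens, Roelands and Wortel [LRW] for JB-algebras. Theorem B gives the general case.

A bijection between open cones is *gauge-preserving* if it is an order isomorphism and homogeneous of degree $1$. It is *gauge-reversing* if it is an order anti-isomorphism and homogeneous of degree $-1$. By the Noll–Schäffer theorem, gauge-preserving bijections extend to linear order isomorphisms; see [RT] for a proof.

**Theorem C.** *Let $f:C\to D$ be a surjective Thompson isometry between the open cones of complete order unit spaces $V$ and $W$. There are order direct sum decompositions $V=V_1\oplus V_2$ and $W=W_1\oplus W_2$, with zero summands allowed, such that*
$$f(x_1+x_2)=f_1(x_1)+f_2(x_2),$$
*where $f_1$ is a linear order isomorphism and $f_2$ is gauge-reversing.*

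*Proof.* Thompson's metric is the length metric of the norms $\|v\|_x=\inf\{\lambda>0:-\lambda x\le v\le\lambda x\}$ [Nu]. We have $\|v\|_x\le e^{d(x,y)}\|v\|_y$, and $d(x,y)\le-\log(1-\|x-y\|_x)$ for nearby points. So Theorem B applies.

The dual unit ball of $\|\cdot\|_x$ is $\operatorname{conv}(K_x\cup-K_x)$. Here $K_x$ is the face of that ball consisting of the positive functionals with value $1$ at $x$.

Let $\psi$ generate an extreme ray of the dual cone of $W$. Then $\psi/\psi(f(x))$ is an extreme point of the dual ball at $f(x)$. Its pullback by $Df(x)$ is extreme, so it lies in $K_x\cup-K_x$. Hence
$$\psi(Df(x)x)=\epsilon_\psi\,\psi(f(x)),\qquad\epsilon_\psi=\pm1 .$$
Since $Df$ is continuous, the sign does not depend on $x$.

Define $\sigma(f(x))=Df(x)x$, so that $\psi(\sigma y)=\epsilon_\psi\psi(y)$. By the Krein–Milman theorem, the functionals $\psi$ separate points and determine both the order and the norms $\|\cdot\|_y$. Therefore $\sigma$ extends to a linear involution of $W$ that preserves each $\|\cdot\|_y$, and the projections $(I+\sigma)/2$ and $(I-\sigma)/2$ are positive. Their ranges give an order direct sum $W=W_1\oplus W_2$.

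The same argument for $f^{-1}$ gives an involution $\rho$ of $V$, with $\rho x=Df(x)^{-1}f(x)$, and a decomposition $V=V_1\oplus V_2$.

Fix $x$, and put $y=f(x)$ and $B=\sigma Df(x)$. Then $B$ is a surjective linear isometry with $Bx=y$. It is an order isomorphism, because $0\le v\le2x$ is equivalent to $\|v-x\|_x\le1$. Also $B\rho x=\sigma y$, so $Bx_j=y_j$ for $j=1,2$. Since
$$V_j=\{v:-\lambda x_j\le v\le\lambda x_j\text{ for some }\lambda>0\},$$
and similarly for $W_j$, we obtain $BV_j=W_j$.

Thus $Df(x)$ maps $V_j$ onto $W_j$ at every point, and $f$ splits as $f_1\times f_2$. At every point, $Df_1$ and $-Df_2$ are order isomorphisms, and
$$Df_1(x_1)x_1=f_1(x_1),\qquad Df_2(x_2)x_2=-f_2(x_2).$$
Integrating along segments and rays, for these maps and their inverses, shows that $f_1$ is gauge-preserving and $f_2$ is gauge-reversing. By the Noll–Schäffer theorem, $f_1$ is linear. $\square$

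Roelands and Tiersma [RT] prove that a complete order unit space whose open cone has a gauge-reversing self-bijection is a unital JB-algebra, ordered by its cone of squares. This applies to $V_2$, through the map $B^{-1}f_2$. Inversion in $V_2$ is gauge-reversing, so its composition with $f_2$ is linear. Combined with their theorem, Theorem C therefore says that
$$f(x_1+x_2)=L(x_1+x_2^{-1})$$
for a linear order isomorphism $L:V\to W$.
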